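\documentclass[12pt]{amsart}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Jst}{J_{\mathrm{st}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[The Dirichlet and Levi problems on almost complex manifolds]{The Dirichlet Problem for Complex Monge-Amp\`ere Equations and the Levi Problem on Almost Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet problem for complex Monge-Amp\`ere equations is studied on almost complex manifolds, with no global strictly plurisubharmonic function given in advance. For every tamed structure on $\R^4$, it is shown to be well posed on all bounded strictly pseudoconvex domains; the Levi problem is solved in its plurisubharmonic form; and every contact type hypersurface in $\R^4$ is proved to be Stein fillable. The existence of strictly plurisubharmonic functions is shown to be $C^0$-stable in real dimension four, and unstable in every higher dimension.
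\end{abstract}

\maketitle

\section{Introduction}

On a strictly pseudoconvex domain of $\C^n$, the complex Monge-Amp\`ere equation can be solved for arbitrary continuous data. This was proved by Bedford and Taylor \cite{BT} with pluripotential theory, and by Wang \cite{Wa} with viscosity methods. Interior regularity in $\C^n$ has recently been much clarified, see \cite{HLT}. One attraction of viscosity methods is that they do not use holomorphic coordinates. Harvey and Lawson \cite{HL} have indeed carried the theory over to almost complex manifolds, where Pli\'s \cite{Pl} has treated smooth data.

\smallskip
The results of \cite{HL, Pl} assume a strictly plurisubharmonic (``psh'') function on the whole domain. In $\C^n$ this function is $|z|^2$. On a complex manifold, Grauert's solution of the Levi problem \cite{Gra} provides one on each strictly pseudoconvex domain without compact subvarieties of positive dimension. Grauert's proof uses holomorphic functions, which a general almost complex structure does not have, and his theorem fails on McDuff's symplectic $4$-manifolds with disconnected convex boundary \cite{Mc2}. To our knowledge, it has not been decided whether the assumption holds for all tamed structures on the ball.

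\smallskip
The purpose of this paper is to decide this in every dimension. The problem under consideration is
\begin{equation}\label{DP}
\begin{cases}
M_J(u)=f & \text{in } \Omega,\\
u=g & \text{on } \partial\Omega,\\
u\in PSH(\Omega,J)\cap C(\ov\Omega),
\end{cases}
\end{equation}
where $M_J$ is the determinant of the Levi form, and $f\in C(\ov\Omega)$, $f\ge0$, $g\in C(\partial\Omega)$. All almost complex structures are smooth. A symplectic form $\omega$ \emph{tames} $J$ if $\omega(v,Jv)>0$ for $v\neq0$.

\medskip
In real dimension four, the assumption can be removed:

\begin{thm}\label{main}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold, and $S\subset X$ an embedded symplectic sphere with $S\cdot S\ge0$. Let $K\subset X\setminus S$ be compact, and let $J$ be an $\omega$-tame structure near $K$ with no nonconstant $J$-holomorphic sphere in $K$. Then there is a smooth strictly psh function near $K$.

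If $K=\ov\Omega$ and $\partial\Omega$ is smooth and strictly pseudoconvex, then {\rm(\ref{DP})} has a unique viscosity solution for all $f$ and $g$. It is smooth when $f>0$ and $g$ are smooth.
\end{thm}

The hypotheses hold for every compact $K\subset\R^4$ and every $J$ tamed by the standard form $\omega_0$. Indeed, a large bidisc embeds in $S^2\times S^2$ away from a fibre, and Stokes' theorem excludes spheres. No bound on the derivatives of $J$ is needed.

\smallskip
The Levi form involves first derivatives of $J$. Nevertheless we have:

\begin{thm}\label{stable}
Let $K$ be a compact subset of a $4$-manifold. The set of structures $J$ which admit a smooth strictly psh function near $K$ is open in the $C^0$ topology.
\end{thm}

Both theorems are false in higher dimensions:

\begin{thm}\label{flex}
Let $(M,J_0)$ have real dimension $2n\ge6$, and let $K\subset M$ be a compact connected domain with smooth nonempty boundary. Let $\alpha<1$. There are structures $J$, arbitrarily $C^\alpha$-close to $J_0$ and equal to $J_0$ outside any given neighborhood of $\partial K$, such that every psh function defined near $K$ is constant on $K$. This property persists under $C^1$-small perturbations of $J$. If a symplectic form is compatible with $J_0$, then $J$ can be taken compatible with it.
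\end{thm}

Take for $K$ the ball of radius $1/2$ in $\C^n$, $n\ge3$. We obtain structures compatible with $\omega_0$, and standard near the unit sphere, for which (\ref{DP}) on the unit ball has no subsolution unless $f$ vanishes on $K$. The range $\alpha<1$ is optimal, since $|z|^2$ stays strictly psh under $C^1$-small perturbations.

\medskip
Next we allow arbitrary boundaries. The notion of a pseudoconcave set is given in Definition \ref{defn}. For a smoothly bounded $D$, condition (b) below is Levi pseudoconvexity.

\begin{thm}\label{levi}
Let $D$ be a relatively compact open subset of an almost complex $4$-manifold $M$. Assume that there is a smooth strictly psh function near $\ov D$, as is the case for every $\omega_0$-tame structure on $M=\R^4$. The following are equivalent:

{\rm(a)} each point of $\partial D$ has a neighborhood $V$ such that some psh function on $D\cap V$ tends to $+\infty$ at $V\cap\partial D$;

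{\rm(b)} $M\setminus D$ is pseudoconcave;

{\rm(c)} $D$ has a continuous strictly psh exhaustion function.
\end{thm}

This is the analogue of Oka's lemma. Diederich and Sukhov \cite{DS} obtained exhaustion functions for domains with $C^3$ boundary, assuming a global strictly psh function.

\medskip
Finally, Theorem \ref{main} has a consequence in which no almost complex structure appears. Recall that $(W,\omega)$ is a \emph{weak filling} of a positive contact structure $\xi$ on $\partial W$ if $\omega|_\xi>0$.

\begin{cor}\label{stein}
Let $X$ and $S$ be as in Theorem \ref{main}. Let $W\subset X\setminus S$ be a compact domain which is a weak filling of $(\partial W,\xi)$, and assume that $\omega$ vanishes on $\pi_2(W)$. Then $\omega|_W$ deforms, through weak fillings of $\xi$, to a Weinstein structure. In particular:

{\rm(a)} every Liouville domain which embeds symplectically in $\R^4$ is Liouville homotopic to a Weinstein domain;

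{\rm(b)} every closed connected contact type hypersurface in $\R^4$ is Stein fillable, by the domain that it bounds.
\end{cor}

When $\xi$ is planar, such a sphere lies in a cap of $W$ by Etnyre \cite{Et}, and the conclusion is due to Wendl \cite{We1} and Niederkr\"uger and Wendl \cite{NW}. Their proofs use the open book on the boundary. Here nothing is assumed about $\xi$. Other restrictions on contact type hypersurfaces were found in \cite{ABW, MT}.

\smallskip
The proof of Theorem \ref{main} has two steps. By a duality argument in the manner of Sullivan \cite{Su}, the only obstruction to a strictly psh function is a compact set with a local maximum property. For complex manifolds such sets were studied by S\l odkowski \cite{Sl}, and this obstruction by Sibony \cite{Si}. A strong maximum principle then shows that the set cannot touch the leaves of the foliations of Gromov \cite{Gr1} and McDuff \cite{Mc1} from one side. Theorem \ref{flex} is an explicit instance of Gromov's convex integration \cite{Gr2}.

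\smallskip
The results have two clear limits. McDuff's examples show that the sphere $S$ cannot simply be dropped, and we do not find a necessary and sufficient topological condition to replace it. Also, we prove nothing about the other natural Monge-Amp\`ere problem on almost complex $4$-manifolds, Donaldson's conjecture on the Calabi-Yau equation \cite{Do}.

\medskip
The plan of the paper is the following. In \S2 we fix notation. In \S3 we introduce pseudoconcave sets and prove the duality. In \S4 we compare these sets with foliations by curves. Theorems \ref{main} and \ref{stable} are proved in \S5, Theorem \ref{levi} in \S6, Corollary \ref{stein} in \S7, and Theorem \ref{flex} in \S8.

\section{Preliminaries on the Levi Form}

Let $\varphi$ be a smooth function on $(M,J)$. We use the following notation:

\medskip
$\bullet$ $L\varphi(v)=L_J\varphi(v)=-d(d\varphi\circ J)(v,Jv)$ is the Levi form, and $M_J(\varphi)$ is its determinant with respect to a fixed Hermitian metric.

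$\bullet$ $|\partial\varphi(v)|^2=d\varphi(v)^2+d\varphi(Jv)^2$.

$\bullet$ $H\varphi=\ker d\varphi\cap\ker(d\varphi\circ J)$ is the complex tangent space of a regular level set.

$\bullet$ A $J$-disc is a map $\gamma(s+it)$ with $\gamma_t=J\gamma_s$. A function is psh if it is upper semicontinuous and subharmonic on all $J$-discs. A smooth $\varphi$ is strictly psh if $L\varphi>0$.

\medskip
For a function $\chi$ of one variable and a $J$-disc $\gamma$,
\begin{equation}\label{chain}
L(\chi\circ\varphi)=\chi'L\varphi+\chi''|\partial\varphi|^2,\qquad \Delta(\varphi\circ\gamma)=L\varphi(\gamma_s).
\end{equation}
Differentiating $\gamma_t=J\gamma_s$ in a chart gives
\begin{equation}\label{gamma}
\Delta\gamma=\Gamma_\gamma(\gamma_s),\qquad \Gamma_x(v)=(\partial_{Jv}J)v+J(\partial_vJ)v .
\end{equation}
There are small $J$-discs with prescribed $\gamma(0)$, $\gamma_s(0)$ and $\gamma_{ss}(0)$, and the small discs centered at a point cover a neighborhood of it \cite{IR}.

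\smallskip
A continuous psh function $u$ is a viscosity subsolution of $M_J(u)=f$ if $M_J(\varphi)\ge f$ wherever a smooth $\varphi$ touches $u$ from above. It is a supersolution if $M_J(\varphi)\le f$ wherever $\varphi$ touches $u$ from below with $L\varphi\geq0$. It is a solution if it is both.

\begin{thm}[\cite{HL, Pl}]\label{HLP}
Suppose that $\ov\Omega$ is compact and has a smooth strictly psh defining function. Then {\rm(\ref{DP})} has a unique viscosity solution. If $f>0$ and $g$ are smooth, the solution is smooth on $\ov\Omega$.
\end{thm}

\begin{lem}\label{defining}
Let $\ov\Omega$ be compact with smooth strictly pseudoconvex boundary. If there is a smooth strictly psh function $\psi$ near $\ov\Omega$, then $\Omega$ has a smooth strictly psh defining function.
\end{lem}

\begin{proof}
By (\ref{chain}), there is a defining function $r$ which is strictly psh on a collar $\{-2\delta\le r\le0\}$. Let $\chi$ be smooth and convex, constant for $t\le-2\delta$, with $\chi'>0$ for $t>-2\delta$ and $\chi(0)=0$. Let $\theta$ be a cutoff equal to $1$ on $\{r\le-\delta\}$ and to $0$ on $\{r\ge-\delta/2\}$. Then $\chi(r)+\epsilon\theta\psi$ works for small $\epsilon>0$.
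\end{proof}

\section{Pseudoconcave Sets}

\begin{defn}\label{defn}
A closed set $\Sigma\subset M$ is \emph{pseudoconcave} if there is no point $p\in\Sigma$ and no smooth $\varphi$ near $p$ such that $L\varphi(p)>0$ and $\varphi|_\Sigma$ has a local maximum at $p$.
\end{defn}

A nonempty compact pseudoconcave set clearly has no strictly psh function in a neighborhood. It is enough to test with hypersurfaces:

\begin{lem}\label{test}
$\Sigma$ fails to be pseudoconcave if and only if there are $p\in\Sigma$ and a smooth $\varphi$ such that $d\varphi(p)\ne0$, $L\varphi>0$ on $H\varphi(p)$, and $\varphi|_\Sigma$ has a local maximum at $p$.
\end{lem}

\begin{proof}
Given such a $\varphi$, the function $e^{\Lambda\varphi}$ is strictly psh at $p$ for large $\Lambda$.

Conversely, let $\varphi$ and $p$ violate Definition \ref{defn}, and suppose $d\varphi(p)=0$. Subtracting $\epsilon|x-p|^2$, we may assume that the maximum is strict and that $D^2\varphi(p)$ is invertible. For each small linear function $\ell$, the restriction of $\varphi+\ell$ to $\Sigma$ has a local maximum at some $p_\ell$ near $p$, where $L(\varphi+\ell)>0$. We are done unless $d\varphi(p_\ell)=-\ell$ for all small $\ell$. In that case $\Sigma$ contains a neighborhood of $p$, by the inverse function theorem. Then $\varphi$ has an ordinary local maximum at $p$, which contradicts $L\varphi(p)>0$.
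\end{proof}

\begin{prop}\label{dual}
Let $K\subset M$ be compact. If there is no smooth strictly psh function near $K$, then $K$ contains a nonempty compact pseudoconcave set.
\end{prop}

\begin{proof}
Let $SK$ be the unit sphere bundle over $K$. The subspace $\{L\psi:\psi\in C^\infty(M)\}$ of $C(SK)$ contains no positive function. By the Hahn-Banach theorem, there is a probability measure $\mu$ on $SK$ with $\int L\psi\,d\mu=0$ for all $\psi$. Let $\Sigma\subset K$ be the projection of its support.

Suppose that $\varphi$ and $p\in\Sigma$ violate Definition \ref{defn}. We may assume that the maximum is strict and $\varphi(p)=0$. Choose a closed ball $B$ about $p$ and $\eta>0$ such that $L\varphi>0$ on $B$ and $\varphi\le-2\eta$ on $\Sigma\cap\partial B$. Let $\chi$ be smooth and convex, with $\chi=0$ for $t\le-\eta$ and $\chi'>0$ for $t>-\eta$. Let $\theta$ be supported in the interior of $B$ and equal to $1$ near $\Sigma\cap B\cap\{\varphi\ge-\eta\}$. For $\psi=\theta\chi(\varphi)$ we have $L\psi\ge0$ over $\Sigma$, and $L\psi>0$ near $p$. Hence $\int L\psi\,d\mu>0$, a contradiction.
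\end{proof}

\section{Foliations by Curves and the Strong Maximum Principle}

In \S\S4--7 the real dimension is four. The following lemma, of Hopf type, is the main tool.

\begin{lem}\label{hopf}
Let $\pi:U\to\C$ be a smooth submersion whose fibres are $J$-curves, and let $\Sigma\subset U$ be pseudoconcave. Let $h$ be a smooth real function on $\C$. Suppose that $h\circ\pi|_\Sigma$ has a local maximum at $p$, and that $dh(\pi(p))\ne0$. Then $\Sigma$ contains a neighborhood of $p$ in the fibre $F$ through $p$.
\end{lem}

\begin{proof}
Put $r=h\circ\pi-h(\pi(p))-|\pi-\pi(p)|^2$. Near $p$ we have $dr\ne0$, and $r\le0$ on $\Sigma$ with equality only on $F$. Since $r$ is constant on the fibres, $Hr=\ker d\pi$, and $Lr$ vanishes on $\ker d\pi$.

Suppose that the conclusion fails. Then arbitrarily near $p$ there is a closed coordinate disc $\{|z-z_0|\le R\}$ in $F$ which meets $\Sigma$ in exactly one point $p'$, lying on its boundary. Extend $s=R^2-|z-z_0|^2$ smoothly off $F$, and set
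\[
\varphi_\epsilon=r+\epsilon e^{\Lambda s}.
\]
Let $p_\epsilon$ be a maximum point of $\varphi_\epsilon$ on the part of $\Sigma$ in a small closed ball about $p'$. From $\varphi_\epsilon(p_\epsilon)\ge\varphi_\epsilon(p')=\epsilon$ we get $s(p_\epsilon)\ge0$ and $r(p_\epsilon)\to0$. Thus $p_\epsilon\to p'$ as $\epsilon\to0$, and $p_\epsilon$ is a local maximum point on $\Sigma$.

Write $\epsilon'=\epsilon\Lambda e^{\Lambda s(p_\epsilon)}$, so that $d\varphi_\epsilon=dr+\epsilon'ds$ at $p_\epsilon$. For small $\epsilon$, a unit vector $v\in H\varphi_\epsilon(p_\epsilon)$ lies within $C\epsilon'$ of $\ker d\pi$. Therefore $Lr(v)\ge-C\epsilon'$ and $|\partial s(v)|^2\ge c$, where $C,c>0$ do not depend on $\Lambda$. By (\ref{chain}),
\[
L\varphi_\epsilon(v)=Lr(v)+\epsilon'\big(Ls(v)+\Lambda|\partial s(v)|^2\big)\ge\epsilon'(c\Lambda-C').
\]
Choosing first $\Lambda$ large and then $\epsilon$ small contradicts Lemma \ref{test}.
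\end{proof}

We recall two sources of foliations.

\begin{thm}[Gromov \cite{Gr1}, see {\cite[\S9.4]{MS}}]\label{gromov}
Give $S^2\times S^2$ a product symplectic form with factors of equal area. For every tamed $J$, the $J$-spheres in the class $[S^2\times\mathrm{pt}]$ are the fibres of a smooth fibration.
\end{thm}

\begin{thm}[McDuff \cite{Mc1}, see {\cite[Ch.~4]{We2}}]\label{mcduff}
Let $J$ be tamed on a closed connected symplectic $4$-manifold $X$, with $c_1\ge1$ on every simple $J$-sphere. Let $S$ be an embedded $J$-sphere with $S\cdot S=0$. Then there are a finite union $E$ of embedded $J$-spheres and a smooth fibration $\pi:X\setminus E\to Z$ over a connected surface, whose fibres are $J$-spheres, one of them being $S$.
\end{thm}

Let $(z,w)$ be the coordinates of $\C^2$, and $B$ the closed unit ball.

\begin{lem}\label{planes}
Let $J$ be a structure on $\C^2$ which equals $\Jst$ outside $2B$ and is sufficiently $C^0$-close to $\Jst$. Then there is a smooth submersion $\pi:\C^2\to\C$ whose fibres are properly embedded $J$-holomorphic planes. Moreover $\pi\to w$ uniformly on $B$ as $\|J-\Jst\|_{C^0}\to0$.
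\end{lem}

\begin{proof}
Compactify to $S^2\times S^2$ and apply Theorem \ref{gromov}. The sphere $S^2\times\{\infty\}$ is a fibre. Each fibre meets the $J$-curve $\{\infty\}\times S^2$ once, transversally. Let $\pi(x)$ be the $w$-coordinate of this intersection for the fibre through $x$.

Let $J_k\to\Jst$ uniformly and $x_k\to x$ in $B$. Gromov compactness holds under uniform convergence of the structures \cite{IS}, and the class cannot split. So the fibres through $x_k$ converge in Hausdorff distance to the standard sphere $\{w=w(x)\}$. Hence $\pi_k(x_k)\to w(x)$.
\end{proof}

We use these planes to detect a failure of pseudoconcavity in a way that is stable in $C^0$. Convergence of closed sets means that the upper and lower limits agree.

\begin{lem}\label{hartogs}
Let $J_k\to J$ locally uniformly, and let closed sets $\Sigma_k$ converge to $\Sigma$. Let $\varphi$ and $p\in\Sigma$ be as in Lemma \ref{test}, for the structure $J$. Put $h(w)=\re w-|w|^2$. Then some arbitrarily small neighborhood of $p$ can be identified with $2B$ so that, for large $k$, there is a submersion $\pi:\C^2\to\C$ with the following properties:

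{\rm(a)} its fibres are properly embedded planes, $J_k$-holomorphic near $B$;

{\rm(b)} $\Sigma_k\cap B$ is nonempty, and $h\circ\pi$ attains its maximum over this set only at interior points of $B$ at which $dh\ne0$.
\end{lem}

\begin{proof}
Assume $\varphi(p)=0$, and take an embedded $J$-disc $\gamma(z)$ at $p$ tangent to $H\varphi$. Choose coordinates in which this disc is $\{w=0\}$, $J(0)=\Jst$, and $d\varphi(0)=\re dw$. Then, with $c>0$,
\[
\varphi=\re(w+qz^2)+c|z|^2+O(|z|^3+|z||w|+|w|^2).
\]
Pull back by the dilation $(z,w)\mapsto(rz,r^2w)$. The block of $J$ which sends $z$-directions to $w$-directions vanishes on $\{w=0\}$, so after dilation it is $O(r)$. The other blocks also converge to those of $\Jst$. Hence the dilated structures tend to $\Jst$ locally uniformly, while $r^{-2}\varphi\to\re(w+qz^2)+c|z|^2$. Take $w+qz^2$ as the new coordinate $w$.

Given $\epsilon>0$, fix $r$ small and then let $k$ be large. We have $|J_k-\Jst|\le\epsilon$ on $2B$, the set $\Sigma_k$ has a point within $\epsilon$ of the origin, and
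\[
\Sigma_k\cap B\subset\{\re w+c|z|^2\le\epsilon\}.
\]
Cut off $J_k$ to $\Jst$ between $\frac32B$ and $2B$, and apply Lemma \ref{planes}. As $\epsilon\to0$, we have $h\circ\pi\le-c|z|^2-|w|^2+o(1)$ on $\Sigma_k\cap B$, and the maximum is at least $-o(1)$. So all maximum points are close to the origin, which gives (b).
\end{proof}

\begin{prop}\label{closed}
If $J_k\to J$ locally uniformly, $\Sigma_k\to\Sigma$, and each $\Sigma_k$ is $J_k$-pseudoconcave, then $\Sigma$ is $J$-pseudoconcave.
\end{prop}

\begin{proof}
Otherwise apply Lemma \ref{hartogs}, and let $F$ be the fibre through a maximum point. Every point of the compact set $F\cap\Sigma_k\cap B$ is a maximum point. By Lemma \ref{hopf}, this set is open in $F$. But $F$ is connected and noncompact.
\end{proof}

\section{Dirichlet Problem}

\textit{Proof of Theorem \ref{main}.} Blowing up points of $S$, we may assume $S\cdot S=0$. Extend $J$ to a tamed structure on $X$ for which $S$ is holomorphic. Every simple $J$-sphere other than $S$ meets the open set $X\setminus(K\cup S)$. After a generic perturbation inside this set, all these spheres are regular \cite[Ch.~3]{MS}, so their index $2c_1-2$ is nonnegative. The perturbation does not change the jets of $J$ along $K$. Thus Theorem \ref{mcduff} applies.

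By Proposition \ref{dual}, it suffices to exclude a nonempty compact pseudoconcave set $\Sigma\subset K$.

\smallskip
We first claim that $\Sigma\subset E$. The set $A=\pi(\Sigma\setminus E)$ is closed in $Z$, because $\pi$ is proper, and it omits the point $\pi(S)$. Suppose that $A$ is not empty. Since $Z$ is connected, there is a coordinate disc whose interior misses $A$ and whose boundary contains a point $a\in A$. This gives a function $h$ with $dh(a)\neq0$ which has a local maximum on $A$ at $a$. By Lemma \ref{hopf}, $\Sigma\cap\pi^{-1}(a)$ is open in $\pi^{-1}(a)$. It is also closed and nonempty. So $K$ contains the sphere $\pi^{-1}(a)$, contrary to the hypothesis. The claim follows.

\smallskip
Let $C$ be one of the spheres of $E$, with its finitely many intersections with the other spheres removed. Since $C\not\subset K$, the closed subset $\Sigma\cap C$ of $C$ is proper. If it is nonempty, then some closed coordinate disc $\{|z-z_0|\le R\}$ in $C$ touches it only at a boundary point $p$. For large $\Lambda$, the function $e^{-\Lambda|z-z_0|^2}$ is strictly subharmonic at $p$, and it has a local maximum on $\Sigma$ there. Extend it smoothly off $C$, and add a large multiple of $\dist(\cdot,C)^2$. The result is strictly psh at $p$, a contradiction. So $\Sigma$ is finite. But a pseudoconcave set has no isolated points, and hence $\Sigma$ is empty.

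\smallskip
The assertions on (\ref{DP}) now follow from Lemma \ref{defining} and Theorem \ref{HLP}. $\Box$

\medskip
\textit{Proof of Theorem \ref{stable}.} Let $J_k\to J$ uniformly near $K$, and suppose that no $J_k$ has a strictly psh function near $K$. Proposition \ref{dual} gives nonempty compact $J_k$-pseudoconcave sets $\Sigma_k\subset K$. A subsequence converges in Hausdorff distance to a nonempty compact $\Sigma\subset K$. By Proposition \ref{closed}, $\Sigma$ is $J$-pseudoconcave. So $J$ has no strictly psh function near $K$ either. $\Box$

\section{Levi Problem}

We do not show that $-\log\dist(\cdot,\partial D)$ is psh. The following weaker inequality is sufficient. Fix a Hermitian metric on $M$.

\begin{lem}\label{oka}
Let $D$ be relatively compact and $\Sigma=M\setminus D$ pseudoconcave. Put $u=-\log\dist(\cdot,\Sigma)$. There are $\delta,C>0$ with the following property. Let $\gamma$ be a $J$-disc with $x=\gamma(0)\in D$, $\dist(x,\Sigma)<\delta$, and $v=\gamma_s(0)$. If a smooth function $\phi$ touches $u\circ\gamma$ from above at $0$, then
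\begin{equation}\label{okaineq}
\Delta\phi(0)\ge-C|v|\big(|v|+|\nabla\phi(0)|\big).
\end{equation}
\end{lem}

\begin{proof}
We work in one of finitely many charts. Near the diagonal,
\[
\dist(x,y)^2=G_{x,y}(x-y,x-y),
\]
where $G_{x,y}$ is a smooth family of symmetric forms and $G_{x,x}$ is the metric. Put $\Phi=-\log\dist$. Let $y\in\Sigma$ be nearest to $x$, let $e=x-y$, and let $H$ be the complex tangent space at $y$ of the level set of $\Phi(x,\cdot)$. It is within $O(|e|)$ of the orthogonal complement of $e$ and $J_xe$. So for small $\delta$ we can write
\[
v=v'+ae+bJ_xe,\qquad v'\in H,\qquad |v'|+\lambda|e|\le C|v|,
\]
where $\lambda=(a^2+b^2)^{1/2}$. Let $\gamma'$ be a $J$-disc with $\gamma'(0)=y$ and $\gamma'_s(0)=v'$, taken constant if $v'=0$. Set $\Psi=\Phi(\gamma,\gamma')$.

\smallskip
We claim that, at $0$,
\begin{equation}\label{compare}
\nabla\Psi=\nabla\phi,\qquad\Delta\Psi\le\Delta\phi .
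\end{equation}
We have $\Phi(\gamma(\zeta),y')\le\phi(\zeta)$ for $y'\in\Sigma$, with equality at $(0,y)$. Since $d_y\Phi$ vanishes on $H$, this gives the first relation. It also gives the second when $v'=0$. If $v'\ne0$, choose a smooth map $\kappa$ from a neighborhood of $y$ to $\C$ with $\kappa\circ\gamma'=\mathrm{id}$. The function
\[
\chi(y')=\Phi\big(\gamma(\kappa(y')),y'\big)-\phi(\kappa(y'))
\]
has a local maximum on $\Sigma$ at $y$. Its differential there is $d_y\Phi\neq0$, so $H\chi=H$. As $H$ is a complex line, Lemma \ref{test} gives $L\chi(v')\le0$. Since $\chi\circ\gamma'=\Psi-\phi$, this proves (\ref{compare}).

\smallskip
It remains to estimate $\Psi$. Let $P=\gamma-\gamma'$. At $0$ we have, using (\ref{gamma}) for the last relation,
\[
P_s=ae+bJ_xe,\qquad P_t=J_xP_s+O(|e||v|),\qquad \Delta P=|e|\,O(|v|^2+\lambda|v|).
\]
Let $q=G_{\gamma,\gamma'}(P,P)$, so that $\Psi=-\frac12\log q$. The first derivatives of $G_{\gamma,\gamma'}$ are $O(|v|)$, and its Laplacian is $O(|v|^2)$ by (\ref{gamma}). Also $G_{x,y}=G_{x,x}+O(|e|)$, and $\lambda|e|\le C|v|$. Therefore
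\[
\frac{q_s}q=2a+O(|v|),\qquad\frac{q_t}q=-2b+O(|v|),\qquad\frac{\Delta q}q=4\lambda^2+O(|v|^2+\lambda|v|).
\]
The terms in $\lambda^2$ cancel in $\Delta\log q$. Hence $|\nabla\Psi|=\lambda+O(|v|)$ and $\Delta\Psi=O(|v|^2+\lambda|v|)$. Together with (\ref{compare}), this yields (\ref{okaineq}).
\end{proof}

\textit{Proof of Theorem \ref{levi}.} It is clear that (c) implies (a).

\smallskip
Assume (a), and suppose that $\Sigma=M\setminus D$ is not pseudoconcave. The point $p$ of Lemma \ref{test} lies on $\partial D$. Apply Lemma \ref{hartogs} with $J_k=J$, $\Sigma_k=\Sigma$, and $2B\subset V$. Let $p^*$ be a maximum point and $F$ its fibre. Then $F\cap\partial B\subset D$. Choose $x_j\to p^*$ with $h(\pi(x_j))>h(\pi(p^*))$, and let $F_j$ be the fibre through $x_j$. We have $F_j\cap B\subset D$, and for large $j$ the sets $F_j\cap\partial B$ stay in a compact subset of $D\cap V$. By the maximum principle on $F_j\cap B$, every psh function on $D\cap V$ is bounded above along $x_j$. This contradicts (a), and so (b) holds.

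\smallskip
Assume (b), and let $\rho$ be strictly psh near $\ov D$. Let $u$, $\delta$, $C$ be as in Lemma \ref{oka}. Taking $\Lambda$ and then $A$ large, we see from (\ref{chain}) that $\psi=Ae^{\Lambda\rho}$ satisfies
\[
L\psi(v)\ge C|v|\big(2|v|+|\partial\psi(v)|\big)\quad\text{on }\ov D .
\]
Let $\phi$ touch $(u+\psi)\circ\gamma$ from above at a point where $\dist(\gamma,\Sigma)<\delta$. Applying (\ref{okaineq}) to $\phi-\psi\circ\gamma$, we obtain
\[
\Delta\phi\ge C|v|^2-C|v||\nabla\phi|\ge-\tfrac C4|\nabla\phi|^2 .
\]
Thus $U=e^{C(u+\psi)/4}$ is subharmonic in the viscosity sense, and hence subharmonic, on every $J$-disc in $\{0<\dist(\cdot,\Sigma)<\delta\}$. For a large constant $m$, the function $\max(U,m)+\rho$ is the required exhaustion. $\Box$

\section{Relations with Stein Fillings}

The passage from a strictly psh function to a Weinstein structure goes back to Eliashberg and Gromov \cite{EG}.

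\medskip
\textit{Proof of Corollary \ref{stein}.} Choose an $\omega$-tame $J$ near $W$ with $J\xi=\xi$. Since $\xi$ is a positive contact structure and $\omega|_\xi>0$, the boundary is strictly pseudoconvex. There is no nonconstant $J$-sphere in $W$, because $\omega$ vanishes on $\pi_2(W)$. By Theorem \ref{main} and Lemma \ref{defining}, $W$ has a strictly psh defining function $\rho$. We may take it to be a Morse function.

Put $\lambda'=-d\rho\circ J$. The form $d\lambda'$ tames $J$, so it is symplectic, and $\lambda'|_{\partial W}$ is a contact form for $\xi$. The Liouville field $Y$ of $\lambda'$ has length comparable to $|d\rho|$, and
\[
d\rho(Y)=\lambda'(JY)=d\lambda'(Y,JY)\ge c\,(|Y|^2+|d\rho|^2).
\]
So $(W,\lambda',\rho)$ is a Weinstein domain. The forms $(1-t)\omega+t\,d\lambda'$ all tame $J$. Hence they are symplectic and positive on $\xi$, and they give the deformation.

\smallskip
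For (a), let $\lambda$ be the given Liouville form and $\xi=\ker\lambda|_{\partial W}$. On $\partial W$, the forms $\lambda$ and $\lambda'$ are positive multiples of each other. Thus $(1-t)\lambda+t\lambda'$ is a Liouville homotopy.

For (b), let $W$ be the bounded domain, and let $\lambda$ be a primitive of $\omega_0$ near $\partial W$ which restricts to a contact form. It differs from a global primitive by a closed form, so $\int_{\partial W}\lambda\wedge\omega_0=\int_W\omega_0^2>0$. Hence $W$ is a filling of $\ker\lambda$. Finally, every Weinstein domain is deformation equivalent to a Stein domain \cite[Ch.~13]{CE}. $\Box$

\begin{rem}
A $4$-dimensional Weinstein domain has connected boundary. The argument above and Proposition \ref{dual} therefore show that McDuff's domains \cite{Mc2} contain a compact pseudoconcave set for every tamed $J$ with strictly pseudoconvex boundary.
\end{rem}

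\section{Higher Dimensions}

Let $K$ be as in Theorem \ref{flex}, let $\rho$ be a defining function of $K$, and put $Y=\partial K$ and $H_J=H\rho|_Y$. The complex rank of $H_J$ is at least $2$. We call a field of Hermitian forms on $H_J$ \emph{admissible} if it has a negative eigenvalue at every point. The aim is to make $L_J\rho$ admissible.

Fix a nondegenerate $2$-form $\omega$ compatible with $J_0$, namely the given symplectic form if there is one.

\begin{lem}\label{step}
Let $J$ be compatible with $\omega$, and let $R$ be a continuous admissible field. Let $U\subset Y$ be open, and let $h,k$ be smooth functions such that $dh-i\,dh\circ J$ and $dk-i\,dk\circ J$ are independent on $H_J$ over $\ov U$. Let $0\le\theta\in C_c^\infty(U)$. Then there are $1$-forms $\beta_N$, supported in a given neighborhood of $Y$, with $\|\beta_N\|_{C^0}=O(1/N)$ and $\|\beta_N\|_{C^1}=O(1)$, such that
\[
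R(v)+\theta|\partial h(v)|^2+d\beta_N(v,Jv)
\]
has an eigenvalue below $-c$ at every point of $Y$. Here $N$ is large, and $c>0$ does not depend on $N$.
\end{lem}

\begin{proof}
Let $a=-dh\circ J$ and $b=-dk\circ J$. Put
\[
P(v)=(dh\wedge a)(v,Jv)=|\partial h(v)|^2,\qquad Q(v)=(dh\wedge b)(v,Jv).
\]
Over $\ov U$, the form $P$ is nonnegative and nonzero on $H_J$, and $Q$ takes both signs. Let $\sigma_0=1+\max\theta$. Choose $T$ so large that $R+\sigma_0P\pm TQ$ is admissible over $\ov U$. Then choose $D$ so large that $R-DP+tQ$ is admissible there for $|t|\le T$. Let $\mathcal G$ be the polygonal path in the $(\sigma,t)$-plane through
\[
(0,0),\quad(-D,0),\quad(-D,T),\quad(\sigma_0,T).
\]
For $(\sigma,t)\in\mathcal G$, the forms $R+\sigma P\pm tQ$ are admissible over $\ov U$. By compactness, there is $\eta>0$ such that $R+\sigma'P\pm tQ$ is uniformly admissible whenever $(\sigma,t)\in\mathcal G$ and $\sigma'\le\sigma+\eta$.

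Parametrize $\mathcal G$ smoothly by $\gamma:\R\to\mathcal G$, with $\gamma=(0,0)$ on $(-\infty,0]$ and $\gamma=(\sigma_0,T)$ on $[1,\infty)$. Let $m:Y\to[\epsilon,1]$ be smooth, equal to $\epsilon$ on the support of $\theta$, and equal to $1$ outside a compact subset of $U$. Define smooth functions of $(x,\tau)$, of period $1$ in $\tau$, by
\[
(\sigma,\tilde t\,)=\gamma\Big(\frac{|\sin2\pi\tau|-m(x)}{\epsilon}\Big),\qquad t=\tilde t\cdot\mathrm{sign}(\sin2\pi\tau).
\]
The mean of $t$ in $\tau$ is zero. Let $\bar\sigma(x)$ be the mean of $\sigma$. We have $\sigma\ge0$ outside a set of $\tau$ of measure $O(\sqrt\epsilon)$. Over the support of $\theta$, we have $\sigma=\sigma_0$ outside a set of measure $O(\epsilon)$. So for small $\epsilon$ we get $\theta-\bar\sigma\le\eta$ on $Y$.

Let $F_1,F_2$ be the periodic primitives in $\tau$ of $\sigma-\bar\sigma$ and $t$ which vanish at $\tau=0$. Extend them in $x$ to a thin collar of $Y$ with a cutoff, and set
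\[
\beta_N=\frac1N\big(F_1(x,Nh)\,a+F_2(x,Nh)\,b\big).
\]
Along $Y$, the form in the statement equals $R+(\sigma+\theta-\bar\sigma)P+tQ+O(1/N)$. This proves the lemma.
\end{proof}

\textit{Proof of Theorem \ref{flex}.} Cover $Y$ by open sets $U_1,\dots,U_l$, with functions $h_j,k_j$ as in Lemma \ref{step} for $J_0$. The independence condition persists for all structures $C^0$-close to $J_0$. Choose $0\le\theta_j\in C_c^\infty(U_j)$ so large that $L_{J_0}\rho-\sum_j\theta_j|\partial h_j|^2$ is admissible. We shall construct compatible structures $J_1,\dots,J_l$, each as $C^\alpha$-close to the previous one as we wish, such that
\begin{equation}\label{induct}
R_j:=L_{J_j}\rho-\sum_{i>j}\theta_i|\partial_{J_j}h_i|^2\quad\text{is admissible on }H_{J_j}.
\end{equation}

Given $J=J_{j-1}$, apply Lemma \ref{step} to $R_{j-1}$, $h_j$, $k_j$ and $\theta_j$. Consider the endomorphisms $A$ which anticommute with $J$ and are symmetric for $\omega(\cdot,J\cdot)$. They lie in the symplectic Lie algebra, and they correspond to the real parts of complex symmetric bilinear forms. So, where $d\rho\neq0$, the map $A\mapsto d\rho\circ(2AJ)$ is onto the cotangent space. Using a smooth linear right inverse, choose $A_N$ with $d\rho\circ(2A_NJ)=-\beta_N$. Put
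\[
J_j=e^{A_N}Je^{-A_N}=e^{2A_N}J.
\]
This structure is compatible with $\omega$. The difference $J_j-J$ is $O(1/N)$ in $C^0$ and $O(1)$ in $C^1$, so it is $O(N^{\alpha-1})$ in $C^\alpha$. Moreover,
\[
-d\rho\circ J_j=-d\rho\circ J+\beta_N+r_N,\qquad\|r_N\|_{C^1}=O(1/N).
\]
Therefore
\[
R_j(v)=R_{j-1}(v)+\theta_j|\partial h_j(v)|^2+d\beta_N(v,Jv)+O(1/N)|v|^2 .
\]
These forms are bounded, and $H_{J_j}$ is within $O(1/N)$ of $H_J$. Hence (\ref{induct}) holds for large $N$.

\smallskip
For $J=J_l$, the form $L_J\rho$ is admissible. This condition is open in $C^1$, and it remains to show that it forces constancy. Let $u$ be psh near $K$, and not identically $-\infty$ on $K$. Suppose that its maximum over $K$ is attained at $p\in Y$. Take a $J$-disc $\gamma$ at $p$ tangent to a negative direction in $H_J$. By prescribing $\gamma_{ss}(0)$, we can arrange
\[
\rho\circ\gamma(\zeta)=-c|\zeta|^2+O(|\zeta|^3),\qquad c>0.
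\]
A small punctured disc then lies in the interior of $K$, and the subharmonic function $u\circ\gamma$ is constant on it. So the maximum is always attained at an interior point. Near such a point $u$ is constant, since it is constant on each small disc centered there. By connectedness, $u$ equals its maximum on the interior of $K$. By upper semicontinuity, it does so on $K$. $\Box$

\end{document}
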